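\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\H{\mathcal H}
\def\D{\mathcal D}
\def\e{\varepsilon}
\def\spt{\operatorname{spt}}
\begin{document}

\title{One-dimensional Brakke flows with finitely many singular times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma_0$ be a finite network in $\R^2$ in which no three edges leave a vertex in the same direction. We construct a Brakke flow starting from $\Gamma_0$ which, except at finitely many times, is a smooth network of unit density with only triple junctions of 120 degrees. If $\Gamma_0$ is any closed rectifiable set of finite length, the same holds after an arbitrarily short initial interval. During that interval the flow consists, for almost all time, of smooth curves meeting at 60 or 120 degrees. The multiplicity-one conjecture is not assumed.
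\end{abstract}
\maketitle

\section{Introduction}

A planar network moves by curvature if its edges have normal velocity equal to their curvature and meet in threes at 120 degrees. This gradient flow of length is a basic model of grain growth. A smooth solution ends when edges or faces shrink away, and the usual way to go on is to pass to the varifold solutions of Brakke \cite{B}.

Kim and Tonegawa \cite{KT1} constructed a global Brakke flow from any closed rectifiable set whose measure grows at most exponentially. In \cite{KT2} they proved the following in the plane: \emph{at almost every time their flow is locally a finite union of $W^{2,2}$ curves meeting at angles of 0, 60 or 120 degrees.} This allows multiplicities, tangencies and junctions of many curves. They suggested that general data should admit a flow with only smooth curves and triple junctions for almost all time, and perhaps for all but countably many times.

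We prove this with \emph{finitely} many exceptional times when the datum is a finite network, under a mild condition at its vertices (Theorem \ref{main1}). For an arbitrary closed rectifiable set of finite length we prove it after any prescribed positive time. For every datum admitted in \cite{KT2}, we obtain a flow whose curves are smooth and free of tangencies at almost every time (Theorem \ref{main2}). Our flows are constructed here, and we make no claim about those produced by the scheme of \cite{KT1}. For rough data we do not remove the initial interval; see Section \ref{Final}.

Short-time existence is known for regular networks \cite{BR,GMP}, and for networks with bounded curvature and distinct tangents at the vertices \cite{INS,LMPS}. The program of continuing the classical flow through its singularities is described in \cite{MNPS}. It faces three difficulties: tangent flows may have multiplicity, they may fail to be unique, and singular times may accumulate. Multiplicity one is known for networks with at most two junctions \cite{MNP}, and uniqueness is known for compact nondegenerate blow-ups \cite{PP}. On the weak side, Stuvard and Tonegawa \cite{ST} constructed Brakke flows whose grains move by the generalized curvature. Tonegawa and Wickramasekera \cite{TW} proved partial regularity under the assumption that all static tangent flows have density less than $2$.

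The proof has three parts. First, small dissipation in a parabolic cylinder rules out topological changes, whatever the multiplicity and however short the edges. The reason is that an almost straight network is calibrated, so a flow cannot lose length and then become almost straight again. For calibrations of partitions see \cite{LM,FHLS}.

Second, we prove a \L ojasiewicz inequality with a logarithmic rate near every shrinker, including noncompact ones with multiplicities. Uniqueness of tangent flows follows along the lines of \cite{S,CS,PP}. Together with the growth of thin gaps, an idea also central to \cite{BK}, this shows that multiplicity can occur only on half-lines, where it is at most two. That is enough to prevent accumulation of singular times.

Third, we extend the restarting method of Ilmanen, Neves and Schulze \cite{INS} to the cusps and unbounded curvature which may then appear.

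Section \ref{Main} states the results and Section \ref{Pre} collects preliminaries. The three parts are carried out in Sections \ref{Small}, \ref{Sing} and \ref{Restart}. Section \ref{Pr} proves the main theorems, and Section \ref{Final} discusses what remains open.

\section{Main results}\label{Main}

\begin{defi}
A \emph{network} is a compact set $\Gamma\subset\R^2$ which is a finite union of \emph{edges}. An edge is a smooth simple closed curve, or a simple rectifiable arc which is smooth away from its possibly equal endpoints. Edges meet only at endpoints, called \emph{vertices}. The components of $\R^2\setminus\Gamma$ are the \emph{faces}. Each face carries a label in $\{1,\dots,N\}$, and the labels on the two sides of an edge are different. We write $E_i$ for the union of the faces labelled $i$.

The network is \emph{regular} if its edges are smooth up to their endpoints and each vertex is a \emph{junction} of three edges at 120 degrees. It is \emph{tame} if every end $\gamma$ of an edge, parametrized by arclength from its vertex $x$, satisfies
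\[
\lim_{s\downarrow0}\frac{\gamma(s)-x}{|\gamma(s)-x|}\ \text{ exists},\qquad
\liminf_{s\downarrow0}\frac{|\gamma(s)-x|}{s}>0,
\]
and at most two ends at any vertex have the same limiting direction.
\end{defi}

Let $\Gamma_0$ be closed and countably $1$-rectifiable with locally finite length, and let $E_{0,1},\dots,E_{0,N}$ be disjoint open sets with union $\R^2\setminus\Gamma_0$. By a \emph{Brakke flow starting from} $\Gamma_0$ we mean an integral Brakke flow $\{V_t\}_{t\ge0}$ with $V_0=|\Gamma_0|$, together with partitions $\{E_i(t)\}_{i=1}^N$ of $\R^2$ up to null sets, such that
\begin{gather*}
E_i(0)=E_{0,i},\qquad \chi_{E_i(t)}\in C([0,\infty);L^1_{loc}),\qquad \|\nabla\chi_{E_i(t)}\|\le\|V_t\|,\\
\lim_{t\downarrow0}\|V_t\|=\H^1\llcorner\textstyle\bigcup_i\partial^*E_{0,i}.
\end{gather*}
As in \cite{KT1}, the continuity of the grains excludes trivial solutions.

\begin{thm}\label{main1}
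Let $\Gamma_0$ be a tame network. There are a Brakke flow starting from $\Gamma_0$ and times $0=T_0<T_1<\dots<T_n$ with the following properties. For every $t$ we have $V_t=|\Gamma_t|$ for a tame network $\Gamma_t$, and $\|V_t\|$ is continuous in $t$. On each $(T_{i-1},T_i)$, $\Gamma_t$ is a smooth flow of regular networks. It is empty for $t>T_n$, and it has only finitely many singular points in $\R^2\times(0,\infty)$.
\end{thm}

\begin{thm}\label{main2}
Let $\Gamma_0$ and $E_{0,i}$ be as above, with $\int_{\Gamma_0}e^{-a|x|^2}d\H^1<\infty$ for every $a>0$. There is a Brakke flow starting from $\Gamma_0$ with the following property.
\begin{enumerate}
\item For almost every $t$, $\spt\|V_t\|$ is a locally finite union of embedded curves of constant multiplicity. They meet only at their endpoints, are smooth away from them, and are $W^{2,2}$ up to them. Consecutive curves at an endpoint make an angle of 60 or 120 degrees. If $N=2$, there are no endpoints.
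\end{enumerate}
If $\H^1(\Gamma_0)<\infty$ and $t_*>0$ is given, the flow can be chosen so that also:
\begin{enumerate}\setcounter{enumi}{1}
\item On $[t_*,\infty)$ it is a smooth flow of regular networks with unit density, except at finitely many times.
\item If $\R^2\setminus\Gamma_0$ has finitely many components, then for almost every $t>0$, $V_t$ has unit density and each vertex is a junction or a crossing of two curves at 60 degrees.
\end{enumerate}
\end{thm}

The growth condition is weaker than that of \cite{KT1,KT2}. The main step is the following result.

\begin{thm}\label{main3}
Let $\Gamma_t$ be a smooth flow of regular networks for $t<T$, or a flow constructed in Theorem \ref{main1}. For every $x_0$, the networks $(\Gamma_t-x_0)/\sqrt{T-t}$ converge as measures as $t\uparrow T$, without passing to a subsequence. The limit is a finite graph. Its edges have multiplicity one, except possibly for half-lines not containing the origin, whose multiplicity is at most two.
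\end{thm}

\section{Preliminaries}\label{Pre}

\subsection{Basic facts}
On an oriented edge let $\tau=e^{i\theta}$, $\nu=i\tau$ and $k=\theta_s$. Orient the edges away from a junction with velocity $v_0$, and put $\lambda=v_0\cdot\tau$. Then $k=v_0\cdot\nu$ there, and
\begin{equation}\label{junc}
\textstyle\sum k=\sum\lambda=0,\qquad k_s+\lambda k\ \text{ is the same on the three edges.}
\end{equation}
Thus $\theta$ modulo $\pi/3$ is continuous on the network. It solves $\theta_t=\theta_{ss}$ with $\sum\theta_s=0$ at junctions, so any lift of it obeys the maximum principle. A bounded face $G$ with $n$ corners satisfies
\begin{equation}\label{area}
\frac{d}{dt}|G|=-\int_{\partial G}k=\frac\pi3n-2\pi\chi(G)\in\frac\pi3\mathbb Z .
\end{equation}

We say that the \emph{length ratios} are at most $\Lambda$ if $\H^1(\Gamma\cap B_r(x))\le\Lambda r$ for all discs in the region considered. Huisken's monotonicity formula gives such a bound at positive times. We freely use this formula, the clearing-out lemma, avoidance of shrinking circles and the compactness of Brakke flows \cite{I,MNPS}, as well as the following results.
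\begin{itemize}
\item[(R1)] \cite{GMP} A regular network generates a smooth flow for a short time, continuous in $C^1$ at the initial time.
\item[(R2)] \cite{W,INS,SW} If smooth flows converge near $X$ to a Brakke flow with Gaussian density at most $3/2$ at $X$, then they converge smoothly near $X$. A flow which is smooth for $t<T$ and has density at most $3/2$ at $(x,T)$ extends smoothly to $t=T$ near $x$. By \cite{TW}, a Brakke flow is smooth near a point where a tangent flow is a static unit-density triod.
\item[(R3)] \cite[Theorem 1.5 and the remarks after it]{INS} If a network is a single graph of sufficiently small slope in a square, then its flow stays a single graph of small slope in a smaller square for a definite time. Local bounds on higher derivatives persist \cite{EH}.
\end{itemize}

The first part of the next lemma is the path argument of \cite[Section 5, Step 5]{KT2}.

\begin{lem}\label{disc}
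Let $\Gamma$ be regular, and let $B$ be a disc with $\int_{\Gamma\cap B}|k|\le\delta\le1/100$.
\begin{enumerate}
\item For every unit vector $e$, each junction in $B$ is joined to $\partial B$ by a path in $\Gamma$ with $\tau\cdot e\ge1/3$.
\item Suppose that $B$ contains a junction and that $\Gamma$ meets $\partial B$ within an angle $\delta$ of the normal. Then $\Gamma\cap\overline B$ is connected. A component $G$ of $B\setminus\Gamma$ which reaches $\partial B$ is a disc and meets $\partial B$ in one arc. The angle of this arc is within $3\delta$ of $\pi-n\pi/3$, where $n\ge1$ is the number of junctions on $\partial G$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), choose at each junction an edge leaving within 60 degrees of $e$.

For (2), let $G$ meet $\partial B$ in $b$ arcs of total angle $\omega$. By Gauss--Bonnet,
\[
\big|2\pi\chi(G)-\tfrac\pi3n-\pi b-\omega\big|\le(2b+1)\delta .
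\]
If $b\ge2$, or if $b=1$ and $n=0$, then $\partial G$ contains a chord without junctions which is close to a diameter. Apply (1) to both normals of that diameter. One of the two paths must cross the chord, which is impossible. Hence $b\le1$. The formula now shows that every $G$ is a disc, since $B$ contains no smooth closed curve of $\Gamma$. The assertions follow.
\end{proof}

\subsection{Piecewise regular flows}
For $X=(x,t)$ put
\[
P_r(X)=B_r(x)\times(t-r^2,t+r^2),\qquad \D(X,r)=\frac1r\iint_{P_r(X)}k^2\,ds\,dt .
\]
An absolute constant $\e_*>0$ will be fixed after Lemma \ref{expander}.

\begin{defi}\label{pw}
A family of networks $\Gamma_t$ on an open interval is a \emph{piecewise regular flow} if the following hold. The measures $\H^1\llcorner\Gamma_t$ and the sets $E_i(t)$ are continuous in $t$. The family is locally a smooth flow of regular networks away from a set of \emph{singular points}, which is finite over each compact time interval. No face is created or split at a singular time. Finally, each singular point $X_0=(x_0,t_0)$ is of one of two types.
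\begin{itemize}
\item[(S1)] A face shrinks to $x_0$ as $t\uparrow t_0$.
\item[(S2)] An edge joining two junctions shrinks to $x_0$. The networks $(\Gamma_t-x_0)/\sqrt{t_0-t}$ converge to a unit-density cone of at least four half-lines, at angles which are multiples of 60 degrees. Moreover $\liminf_{r\downarrow0}\D(X_0,r)\ge\e_*$.
\end{itemize}
\end{defi}

Such a flow is a Brakke flow. The number of faces does not increase, so there are finitely many points of type (S1) after any given time. By Euler's formula, the number of edges of a regular network is at most three times the number of its bounded faces.

A \emph{piece} of a flow is a compact part cut out by finitely many points, near each of which the flow is a single, uniformly smooth curve.

\begin{lem}\label{avoid}
Distinct components of a piece stay a positive distance apart, uniformly on bounded time intervals.
\end{lem}
\begin{proof}
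The distance from a cut point to the other components is bounded below. At any other closest pair, neither point is a junction, because some edge at a junction points towards the other point. So the usual comparison principle applies. The separation persists across a singular time by avoidance of shrinking circles.
\end{proof}

\section{Flows with small dissipation}\label{Small}

In this section the flows are piecewise regular, with length ratios at most $\Lambda$. Suppose that $\Gamma^j_t$ satisfy $\D(0,1)\to0$. Since
\[
\Big|\frac d{dt}\int_{\Gamma_t}\psi\Big|\le\int_{\Gamma_t}\big(|\psi|k^2+|\nabla\psi||k|\big),
\]
a subsequence converges in $B_1$, uniformly in $t$, to a measure independent of $t$. We call it the \emph{static limit}. Using times at which $\int k^2\to0$, we see that it is a stationary integral varifold \cite{A}, hence a locally finite union of segments \cite{AA}. By clearing out, the convergence is also locally in the Hausdorff sense.

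\begin{lem}\label{flat}
If the static limit is a diameter with multiplicity $m$, then on compact subsets of $P_1(0)$ the flows consist, for large $j$, of $m$ disjoint graphs converging smoothly to the diameter.
\end{lem}
\begin{proof}
\textbf{Step 1: junctions persist from one scale to the next.}
Call a nonsingular time $t'$ \emph{good} for $(X,r)$ if $|t'-t|<r^2$ and $r\int_{\Gamma_{t'}\cap B_r(x)}k^2\le\e$. Good times exist if $\D(X,r)\le\e$. We claim the following for small $\e=\e(\Lambda)$. If $\D(X,r)\le\e$ and some slice good for $(X,r)$ has no junction in $B_{r/2}(x)$, then no slice good for $(X,r/2)$ has a junction in $B_{r/4}(x)$.

Otherwise, normalize $r=1$ and let $\e\to0$. Both slices converge to the same static limit. The first shows that in $B_{1/2}(x)$ this limit consists of chords which do not cross. The second, with Lemma \ref{disc}(1), gives a point of $\overline B_{1/4}(x)$ near which the limit is not contained in a line. This is a contradiction.

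\textbf{Step 2: two lines which no junction crosses.}
Let the diameter lie on the $x_1$-axis, and project the measure $k^2ds\,dt$ to this axis. By the weak maximal inequality, for all $a$ outside a set of measure $o(1)$, the projected measure of $(a-r,a+r)$ is at most $\e r$ for every $r$. Choose such numbers $a^-,a^+$ near the two ends of the diameter, avoiding the abscissas of singular points. Take a box $Q=[a^-,a^+]\times[-h,h]$ compactly contained in $B_1$, and times $t_1,t_2$ near $-1,1$ at which $\int_{B_1}k^2\to0$.

Let $X$ lie on a vertical side of $Q$, at a time in $[t_1,t_2]$. Then $\D(X,r)\le\e$ for all $r\le r_0$, with $r_0$ independent of $j$. For large $j$ there is a slice good for $(X,r_0)$ with no junction in $B_{r_0/2}(x)$, by Lemma \ref{disc}(1) and the Hausdorff convergence. Step 1 gives the same at every scale $2^{-n}r_0$. Hence $X$ is not a junction.

\textbf{Step 3: graphs.}
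At $t_1$ and $t_2$ the slices in $Q$ are $m$ graphs of small slope. By the Sturm theorem \cite{An}, the number of intersections with a vertical line free of junctions and singular points does not increase, and it drops at a tangency. So each vertical side is crossed transversally exactly $m$ times throughout $[t_1,t_2]$.

Until a junction or singular point appears in $Q$, the slice therefore consists of $m$ arcs joining the two sides. There can be no first such appearance. Indeed, it would be in the interior of $Q$, and both a smooth junction and a point of type (S1) or (S2) require a junction or a closed curve there slightly earlier.

Every vertical line in $Q$ now meets the arcs at least $m$ times, and at most $m$ times by \cite{An}. So there are no tangencies and the arcs are graphs. The interior estimates of \cite{EH} give smooth convergence.
\end{proof}

\begin{lem}\label{gate}
There are $\e_1,C>0$, depending only on $\Lambda$, with the following property. If $\e=\D(0,1)\le\e_1$, there is $b\in[1/2,3/4]$ such that for $|t|\le3/4$ no junction or singular point lies within $1/C$ of $\partial B_b$. Moreover, $\Gamma_t$ crosses $\partial B_b$ transversally at no more than $C$ points $p_i(t)$, with outward tangents $\tau_i(t)$, and
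\[
|\dot p_i|+|\dot\tau_i|\le C\sqrt\e .
\]
\end{lem}
\begin{proof}
Argue by contradiction with $\e\to0$. Choose a circle which avoids the vertices of the static limit and is transversal to its segments. Lemma \ref{flat} applies near the intersection points. There $k_t=k_{ss}+k^3$ is a linear equation for $k$ with bounded coefficients, so $|k|+|k_s|\le C\sqrt\e$.
\end{proof}

\begin{thm}\label{noreturn}
There is $\e=\e(\Lambda)>0$ such that, if $\D(X,r)\le\e$, then $P_{r/4}(X)$ contains no singular point.
\end{thm}
\begin{proof}
Normalize $X=0$ and $r=1$, and take $b$ from Lemma \ref{gate}. By the maximal inequality there is a nonsingular $t_1\in[-3/4,-1/2]$ at which both $t\mapsto\int_{\Gamma_t\cap B_1}k^2$ and its maximal function are at most $C\e$. Suppose that $X_0=(x_0,t_0)$ is an earliest singular point in $B_b\times(t_1,1/16]$.

On each component of $\Gamma_{t_1}\cap\overline B_b$, the angle $\theta$ has a lift with oscillation at most $C\sqrt\e$. By Lemma \ref{gate} and the maximum principle, this lift stays within $\zeta:=C\sqrt\e$ of a constant for $t_1\le t<t_0$. By \eqref{area}, faces contained in $B_b$ have constant area. Hence $X_0$ is of type (S2).

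Put $r_1=\min\{\sqrt{t_0-t_1},1/C\}$. The choice of $t_1$ gives $\D(X_0,r_1)\le C\e$. We shall find $\vartheta\in(0,1/2)$ and $\e_0<\e_*$, depending only on $\Lambda$, such that for small $\e$ and all $R\le r_1$,
\begin{equation}\label{iter}
\D(X_0,R)\le\e_0\quad\Longrightarrow\quad\D(X_0,\vartheta R)\le\e_0 .
\end{equation}
Iterating \eqref{iter} contradicts (S2).

Rescale so that $X_0=0$ and $R=1$, and let $B$ be the new disc given by Lemma \ref{gate}. At time $t_-=-\vartheta^2$, each component of $\Gamma_{t_-}\cap\overline B$ has its tangents within $\zeta$ of a rotated copy of the sixth roots of unity. Let $\xi$ be the root nearest to $\tau$. It is constant on each edge, and its outward values sum to zero at each junction. If $\xi_i$ is its outward value at $p_i$, then $\int\xi\cdot\tau=\sum\xi_i\cdot p_i$. Keeping the $\xi_i$ fixed, define
\[
\mathcal E(t)=\H^1(\Gamma_t\cap B)-\sum_i\xi_i\cdot p_i(t).
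\]
Then $\mathcal E$ is continuous, $\mathcal E(t_-)=\int(1-\xi\cdot\tau)\le C\zeta^2$, and at nonsingular times
\[
\dot{\mathcal E}=-\int_{\Gamma_t\cap B}k^2+\sum_i(\tau_i-\xi_i)\cdot\dot p_i .
\]
For $t_-\le t\le2\vartheta^2$ we have $|\dot p_i|\le C\sqrt{\e_0}$ and $|\tau_i-\xi_i|\le\zeta+C\sqrt{\e_0}\,\vartheta^2$.

Choose a nonsingular $t_+\in[\vartheta^2,2\vartheta^2]$ with $\int_{\Gamma_{t_+}\cap B}|k|\le C\sqrt{\e_0}/\vartheta$. By Lemma \ref{avoid}, the boundary points of any component of $\Gamma_{t_+}\cap\overline B$ belonged to one component at time $t_-$. Their vectors $\xi_i$ thus lie in one copy of the sixth roots of unity. If $C\sqrt{\e_0}/\vartheta\le1/100$, they extend to a field $\xi$ as before. Hence $\mathcal E(t_+)\ge0$. Integrating $\dot{\mathcal E}$ over $[t_-,t_+]$ gives
\[
\D(0,\vartheta)\le C\big(\zeta^2/\vartheta+\e_0\vartheta^3\big).
\]
Choosing $\vartheta$, then $\e_0$, then $\e$ small proves \eqref{iter}.
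\end{proof}

We next show that two kinds of gaps cannot become thin under rescaling.

\begin{lem}\label{strip}
\begin{enumerate}
\item There are no two disjoint curves moving by curvature in $\{|x|<200\sqrt{-t}\}$, for small $t<0$, such that every sequence of parabolic blow-ups at the origin has a subsequence along which both converge smoothly to one static line through the origin.
\item For $t_1\le t\le t_2<0$, let a smoothly evolving arc of a network have exactly three corners, all turning towards one side. Suppose that it ends in two graphs $u^-<u^+$ over $\sqrt{-t}\le x_1\le7\sqrt{-t}$, of slope at most $1/20$. Suppose also that the arc and the vertical segment between the graphs at $x_1$ enclose a region on that side, to the left of the segment, of area $A(x_1,t)$. Then
\[
A(7\sqrt{-t_2},t_2)/|t_2|\ \ge\ A(\sqrt{-t_1},t_1)/|t_1| .
\]
\end{enumerate}
\end{lem}
\begin{proof}
For two graphs put $w=u^+-u^-$. Their angles satisfy $\theta^+-\theta^-=aw'$, where $a$ is close to $1$, and $w_t=(aw')'$.

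(1) Let $d(r)$ be the distance between the parts of the curves in $B_{15r}$ at time $-r^2$. For small $r$, write both curves as graphs over $|x_1|\le10r$ for $-r^2\le t\le-r^2/100$. Comparison with a subsolution gives
\[
w\ge d(r)\Big(1-\frac{x_1^2+3(t+r^2)}{100r^2}\Big).
\]
Hence $d(r/10)\ge d(r)/2$. This contradicts $0<d(r)=o(r)$.

(2) The three corners contribute a turning of $\pi$, so Gauss--Bonnet gives $A_t=\theta^+-\theta^-=aA''$, with $|a-1|\le1/400$. Put $y=x_1/\sqrt{-t}$, $\sigma=-\log(-t)$ and $\tilde A=A/|t|$. Then
\[
\tilde A_\sigma=a\tilde A_{yy}-\tfrac y2\tilde A_y+\tilde A\qquad(1\le y\le7).
\]
The function $\psi=y^2-1-y^4/40$ is negative at $y=1$ and $y=7$, and its maximum is $9$. On $[1,7]$ it satisfies $|\psi''|\le13$ and
\[
\psi''-\tfrac y2\psi'+\psi=1-\tfrac1{40}(12y^2-y^4)\ge\tfrac1{10}.
\]
So it is a subsolution. Since $\tilde A$ increases in $y$, comparison with $\tilde A(1,\sigma_1)\psi/9$ proves the claim.
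\end{proof}

\begin{prop}\label{limit}
Let piecewise regular flows $\Gamma^j_t$ have uniformly bounded length ratios on compact subsets of space-time, and converge to a Brakke flow $\mu_t$. For almost every $t$, the measure $\mu_t$ is as in Theorem \ref{main2}(1). If in addition $\spt\mu_t$ is compact and the faces of $\Gamma_t^j$ have areas bounded below, then $\mu_t$ has unit density and each vertex has three or four edges.
\end{prop}
\begin{proof}
Pass to a subsequence along which the measures $k^2ds\,dt$ converge to a Radon measure $\mathcal K$. Almost every $t_0$ is nonsingular for all $j$ and has two further properties for all $R$. First, $\mathcal K(B_R\times[t_0-s,t_0+s])=O(s)$. Second, by Fatou's lemma, $\int_{\Gamma^j_{t_0}\cap B_R}k^2$ is bounded along a subsequence.

Let $x_0\in\spt\mu_{t_0}$ and $X_0=(x_0,t_0)$. Then $\limsup_j\D(X_0,r)=O(r)$. So every tangent flow at $X_0$ is a static cone, and by Theorem \ref{noreturn} the flows have no singular points near $X_0$ for large $j$. If a tangent cone is a line, then Lemma \ref{flat} and the strong maximum principle show that $\mu_{t_0}$ is one smooth curve with constant multiplicity near $x_0$.

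Otherwise, apply Lemma \ref{flat} along the half-lines of the tangent cones at every small scale. For some $r_0>0$, the flows converge smoothly, as unions of almost radial arcs, on compact subsets of
\[
\{\tfrac12\sqrt{|t-t_0|}<|x-x_0|<r_0\}.
\]
By the strong maximum principle, two limit arcs either coincide at $t_0$ or are disjoint for all $t$ near $t_0$. The arcs at $t_0$ have curvature in $L^2$, so they are $C^1$ up to $x_0$. In particular the tangent cone is unique.

Junctions of $\Gamma^j_{t_0}$ converge to $x_0$, since disjoint curves cannot converge to this cone. This is impossible if $N=2$. Lemma \ref{disc}(2), in arbitrarily small discs, shows that consecutive arcs meet at 0, 60 or 120 degrees.

Suppose that two distinct consecutive arcs are tangent. The face of $\Gamma^j_{t_0}$ between them then closes up near $x_0$ with three corners, and it keeps them for $t$ near $t_0$. By Lemma \ref{strip}(2), its part in $B_{8\sqrt s}(x_0)$ at time $t_0-s$ has area at least $cs$, for all small $s$ and $j\ge j(s)$. This part meets $\partial B_{8\sqrt s}(x_0)$ only between the two arcs. It therefore lies within $o(\sqrt s)$ of the cone and has area $o(s)$, a contradiction.

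For the last assertion, consider two adjacent sheets converging to an edge of higher multiplicity. They bound an annulus, or a strip which is closed at both ends by Lemma \ref{disc}(2). This gives faces of arbitrarily small area. So the density is one, and by balance each vertex has three, four or six edges. At a vertex with six edges, each outer face has two corners. The approximating network is then not a tree near the vertex, since a tree has an outer face with one corner. This again gives faces of arbitrarily small area.
\end{proof}

\section{Behavior at a singular time}\label{Sing}

\subsection{A \L ojasiewicz inequality}
Put $r=|x|$ and $\rho=e^{-r^2/4}$, and let $J$ be the rotation by $\pi/2$. For a regular network define
\[
F(\Gamma)=\int_\Gamma\rho,\qquad \Phi=k\nu+\frac{x^\perp}2,\qquad \eta^2=\int_\Gamma|\Phi|^2\rho .
\]
Along the rescaled flow $\tilde\Gamma_\sigma=(\Gamma_t-x_0)/\sqrt{T-t}$, $\sigma=-\log(T-t)$, we have
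\begin{equation}\label{huisken}
\frac{dF}{d\sigma}=-\eta^2,\qquad \frac d{d\sigma}\int\psi\rho=\int(\nabla\psi\cdot\Phi-\psi|\Phi|^2)\rho .
\end{equation}
Curves with $\Phi=0$ are the geodesics of $g=\rho^2dx^2$. On any edge,
\begin{equation}\label{clair}
(\rho\tau)_s=\rho\Phi+\nabla\rho,\qquad c_s=\rho\,\Phi\cdot Jx\quad\text{for } c:=\rho\,\tau\cdot Jx .
\end{equation}
Let $\mathcal N_\Lambda$ be the class of regular networks with at most $\Lambda$ edges and length ratios at most $\Lambda$. On this class $F$ is continuous for the weak topology of measures.

\begin{lem}\label{shrinker}
Let $\Gamma^j\in\mathcal N_\Lambda$ converge to $\Sigma$, with $\eta\to0$. Along a subsequence the edges converge in $C^1_{loc}$, and $\Sigma$ is a finite embedded graph of geodesics with constant multiplicities. Its vertices are the limits of junctions, and the angles there are multiples of 60 degrees. Its unbounded edges lie on lines through the origin. If $\Sigma$ is not a cone, it contains a cycle, and so does $\Gamma^j$ nearby.
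\end{lem}
\begin{proof}
The curvature is locally bounded in $L^2$, so the edges subconverge to geodesics. Away from the limits of junctions these cannot cross, so two which meet coincide. Lemma \ref{disc}(2) applies in small discs around the vertices.

On a geodesic, $c$ is constant and $|c|\le r\rho$. So a geodesic is bounded unless it lies on a line through the origin. Outside a disc of radius $R>\sqrt2$ containing the vertices, $r$ has no local minimum on a geodesic. Every arc there thus reaches the disc, and there are finitely many arcs.

The numbers $c$, counted with multiplicity, sum to zero at each vertex and vanish on unbounded edges. If $\Sigma$ has no cycle they all vanish, and $\Sigma$ is a cone. Cycles lift to $\Gamma^j$ because $\Gamma^j$ is connected near each vertex.
\end{proof}

We use curve selection and the \L ojasiewicz inequalities from \cite{BM}.

\begin{lem}\label{analytic}
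Let $f$ and $\gamma=(\gamma_1,\dots,\gamma_n)$ be real analytic near a closed ball. There are $\kappa,s_0>0$ such that
\[
\Pi\le|\gamma(z)|^\kappa|W|,\qquad\text{where }\ \Pi=\sum a_l\gamma_l(z),\quad W=\nabla f(z)+\sum a_l\nabla\gamma_l(z),
\]
whenever $z$ is in the ball, $0\le a_l\le1$, $\gamma_l(z)\ge0$, $|\gamma(z)|\le s_0$, $\Pi>0$ and $|f(z)|\le\Pi|\gamma(z)|$.
\end{lem}
\begin{proof}
It suffices to show that $\Pi/|W|\to0$ uniformly on this set as $|\gamma|\to0$. Indeed, its supremum over $|\gamma|\le s$ is a subanalytic function of $s$, and is then bounded by a positive power of $s$.

Suppose this fails. Curve selection gives an analytic curve $(z(s),a(s))$, lying in the set for $s>0$, with $\gamma(z(0))=0$ and $|W|\le C\Pi$. Then $f(z(0))=0$. Each $\gamma_l(z(s))$ is analytic, nonnegative and zero at $0$, so $\dot\gamma_l\ge\gamma_l/(2s)$ for small $s$. Hence
\[
\dot f=W\cdot\dot z-\sum a_l\dot\gamma_l\le-\Pi/(4s).
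\]
As $\Pi$ is asymptotic to a multiple of a power of $s$, we get $|f|\ge\Pi/C$. This contradicts $|f|\le\Pi|\gamma|$.
\end{proof}

\begin{prop}\label{loj}
For every Radon measure $\Sigma$ and every $\Lambda$ there is $\kappa>0$ such that
\[
|F(\Gamma)-F(\Sigma)|\le\eta\,|\log\eta|^{-1-\kappa}
\]
for all $\Gamma\in\mathcal N_\Lambda$ which are sufficiently close to $\Sigma$ and have sufficiently small $\eta$.
\end{prop}
\begin{proof}
Otherwise there are $\Gamma^j\to\Sigma$ with $\eta\to0$ which violate the inequality with $\kappa=1/j$. It suffices to prove it along a subsequence, with some fixed $\kappa>0$ and a constant factor. We pass to subsequences freely and omit $j$.

Use Lemma \ref{shrinker} to fix $R_0\ge2$ such that $\Sigma$ consists of radial half-lines outside $B_{R_0-1}$. Let $q_1,\dots,q_m$ be the points of $\Gamma\cap\partial B_{R_0}$. Let $\varphi$ be the polar angle and $\beta$ the angle from $x/r$ to $\tau$, so that $c=r\rho\sin\beta$. Let $\varphi_i,\beta_i,c_i$ be the values at $q_i$ for the outward orientation, and put $\bar c=\max|c_i|$. On $\Gamma^e=\Gamma\setminus B_{R_0}$ define
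\[
D=\int_{\Gamma^e}\rho\sin^2\beta,\qquad D'=\int_{\Gamma^e}r^{-2}\rho\sin^2\beta .
\]
Both tend to zero. By \eqref{clair}, for a vector field $Y$,
\begin{equation}\label{fv}
\int_{\Gamma^e}(\rho\,\tau\cdot Y_s+\nabla\rho\cdot Y)=-\int_{\Gamma^e}\rho\,\Phi\cdot Y-\sum_i(\rho\,\tau\cdot Y)(q_i).
\end{equation}

\textbf{Step 1: reduction to finitely many variables.}
Fix $\ell>0$ small compared with the injectivity radius of $g$ on $\overline B_{R_0}$. Divide $\Gamma\cap\overline B_{R_0}$ into a fixed number of arcs of $g$-length at most $\ell$, with fixed incidence relations. The nodes include the junctions and the $q_i$.

For an arc $e$ from $p_e$ to $p_e'$, let $y_e$ lie at distance $\ell$ behind $p_e$ on the geodesic tangent to $e$ at $p_e$. Let $z$ be the list of all nodes and all $y_e$. We may assume that $z\to z_0$. With $\Psi(r)=\int_r^\infty e^{-s^2/4}ds$, put
\[
f(z)=\sum_e\big(d_g(y_e,p_e')-d_g(y_e,p_e)\big)+\sum_i\Psi(|q_i|).
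\]
This is analytic near $z_0$, even if some arcs shrink to points.

The angle between $\tau$ and $\nabla d_g(y_e,\cdot)$ vanishes at $p_e$. Its derivative along $e$ is bounded by a constant times itself, plus $|\Phi|$. So it is $O(\eta)$ on $e$. The term of $f$ belonging to $e$ therefore differs from $\int_e\rho$ by $O(\eta^2)$, and its derivative in $y_e$ is $O(\eta)$. The tangents balance at interior nodes, so
\begin{equation}\label{grad}
\nabla f(z)=\sum_ic_i\nabla\varphi_i+O(\eta+\bar c^2).
\end{equation}

Now take $Y=h(r)x/r$ in \eqref{fv}, with $h=\Psi/\rho$. We have $h'=rh/2-1$ and $|h|/r+|h'|\le C/r^2$. Thus
\[
\int_{\Gamma^e}\rho=\Psi(R_0)\sum_i\cos\beta_i+\int_{\Gamma^e}\Big(\frac hr-h'\Big)\rho\sin^2\beta+\int_{\Gamma^e}\rho h\,\Phi\cdot\frac xr .
\]
Since $|\Phi\cdot x/r|=|\Phi||\sin\beta|$, it follows that
\begin{equation}\label{value}
|F(\Gamma)-f(z)|\le C(\eta^2+\bar c^2+D').
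\end{equation}
Hence $f(z_0)=F(\Sigma)$ and $\nabla f(z_0)=0$. By the classical \L ojasiewicz inequality, for some $\alpha\in(0,1]$,
\begin{equation}\label{cl}
|f(z)-f(z_0)|\le C|\nabla f(z)|^{1+\alpha}\le C(\eta+\bar c)^{1+\alpha}.
\end{equation}

\textbf{Step 2: the region where the ends are graphs.}
Fix $\delta\in(0,1/20)$ with $(1-\delta)(1+\alpha)>1+\delta$, and put $Q=\max\{D,\eta^{3/2}\}$. If $Q=0$, then \eqref{value} and \eqref{cl} give $F(\Gamma)=F(\Sigma)$. Otherwise define $R\to\infty$ by $\rho(R)=Q^{1-\delta}$.

We claim that in $R_0\le r\le R$ there is no junction and $|\sin\beta|\le1/2$. A point $x$ violating this has $r_1=|x|\to\infty$. Consider $B_{a/r_1}(x)$, with a small constant $a=a(\Lambda)$. In this disc $\int|\Phi|\to0$, because $\eta^2/\rho(R)\to0$. Hence $\int|k|\le\Lambda a+o(1)\le1/100$ there. Following a path from $x$ in the angular direction, as in Lemma \ref{disc}(1), we find a curve of length $a/r_1$ with $|\sin\beta|\ge1/4$. Thus $D\ge\rho(R)/(CR)\gg Q$, a contradiction.

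So this annulus contains only $m$ radial graphs, starting at the $q_i$. On each, $c$ varies by at most $C\eta$, by \eqref{clair}. At some radius in $[R-1/R,R]$ we have $\rho\sin^2\beta\le RD$, so that $c^2\le CR^3Q^{2-\delta}$ there. Therefore
\begin{equation}\label{cb}
|c|\le C\eta+Q^{1-\delta}\qquad\text{on all these graphs.}
\end{equation}
Split $D'$ at $R/2$, and use $\rho(R/2)\ge Q^{1/4}$ and $\eta\le Q^{2/3}$. This gives
\[
D'\le4D/R^2+CQ^{4/3-1/4}\le CQ/R^2 .
\]
With \eqref{value} and \eqref{cl} we obtain
\[
|F(\Gamma)-F(\Sigma)|\le C\eta^{1+\alpha}+CQ/R^2 .
\]
It now suffices to show, for some $\kappa'\in(0,1]$, that
\begin{equation}\label{goal}
Q\le C\eta R^{-\kappa'} .
\end{equation}
Indeed, \eqref{goal} implies $Q\le\eta$, hence $R^2\ge2|\log\eta|$, and the proposition follows. To prove \eqref{goal} we may assume $\eta\le QR$. Then $Q=D$ and $\bar c\le CD^{1-\delta}$.

\textbf{Step 3: ends which are joined far away are close together.}
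Take $Y=\chi(r)x/(r\rho)$ in \eqref{fv}, where $\chi$ is nonincreasing, equals $1$ for $r\le1.2R$ and vanishes for $r\ge1.3R$. We get
\[
\int_{\Gamma^e}\chi\Big(\frac r2-\frac1r\Big)\sin^2\beta\le m+\int_{\Gamma^e}\chi|\Phi|\le m+C\eta\Big(\frac R{\rho(1.3R)}\Big)^{1/2}\le m+1 .
\]
By the Cauchy--Schwarz inequality, $\int|d\varphi|=\int|\sin\beta|/r$ over $R/2\le r\le1.2R$ is at most $C/R$. The same bound holds over $R_0\le r\le R/2$, by \eqref{cb}. So each component $K$ of $\Gamma\cap\{R_0\le r\le1.2R\}$ has angular width at most $C/R$.

Order the points $q_i$ of each $K$ by angle. Let $\gamma_l$ be the angles between consecutive points of the same $K$. We may assume that they are given by fixed analytic functions of $z$. They satisfy $0<\gamma_l\le C/R$.

\textbf{Step 4: the forces across these gaps have a sign.}
Apply \eqref{fv} on $K$ with $Y=\chi(r)H(\varphi)Jx$, where now $\chi=1$ for $r\le1.1R$ and $\chi=0$ for $r\ge1.2R$. Since $\rho(1.1R)=D^{1.21(1-\delta)}$,
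\[
\int_K\chi H'\rho\sin^2\beta=-\sum_{q_i\in K}c_iH(\varphi_i)+O(\eta'\sup|H|),\qquad\eta':=\eta+D^{1.1}.
\]
The errors, summed over all $K$, obey the same bound.

Taking $H=1$ gives $\sum_{q_i\in K}c_i=O(\eta')$. Let $a_l^0$ be minus the sum of the $c_i$ over the points of $K$ after the gap $\gamma_l$. Taking for $H$ an increasing step from $0$ to $1$ across this gap gives $a_l^0\ge-C\eta'$. Put $a_l=\max\{a_l^0,0\}$.

Finally take $H=\varphi-\varphi_K$, where $\varphi_K$ is the angle of the first $q_i$ in $K$, or of any point of $K$ if there is none. Summing over $K$, and using \eqref{grad} for the second inequality, we get
\[
D\le\Pi+C\eta/R+CD^{1.1},\qquad|W|\le C\eta',
\]
in the notation of Lemma \ref{analytic}.

If $\Pi<D/2$, then \eqref{goal} follows. Otherwise $|\gamma|\ge\Pi/|a|\ge D^\delta/C$, and \eqref{cl} gives
\[
|f(z)-f(z_0)|\le CD^{(1-\delta)(1+\alpha)}\le\Pi|\gamma| .
\]
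Lemma \ref{analytic}, applied to $f-f(z_0)$, yields $D\le2\Pi\le CR^{-\kappa'}(\eta+D^{1.1})$. This proves \eqref{goal}.
\end{proof}

\begin{cor}\label{stable}
Given $\Lambda$ and a neighborhood $\mathcal U$ of $\Sigma$, there is a neighborhood $\mathcal U'$ with the following property. A rescaled piecewise regular flow which starts in $\mathcal U'$, lies in $\mathcal N_\Lambda$ at nonsingular times, and always satisfies $F\ge F(\Sigma)$, remains in $\mathcal U$.
\end{cor}
\begin{proof}
Put $u=F-F(\Sigma)$. While the flow is near $\Sigma$, Proposition \ref{loj} gives $\eta\ge u|\log u|^{1+\kappa}/C$. Since $\dot u=-\eta^2$,
\[
\int\eta\,d\sigma\le C|\log u(\sigma_0)|^{-\kappa},\qquad\int\eta^2d\sigma\le u(\sigma_0),
\]
where $\sigma_0$ is the starting time. The second identity of \eqref{huisken} keeps the flow near $\Sigma$.
\end{proof}

\subsection{Tangent flows and the limit network}

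\begin{thm}\label{structure}
Let $\Gamma_t$ be piecewise regular on an interval with right endpoint $T<\infty$. For every $x_0$ the conclusion of Theorem \ref{main3} holds, and the limit $\Sigma$ is of one of three types.
\begin{itemize}
\item[(a)] It is empty, or a line or triod of unit density.
\item[(b)] It is a unit-density cone of at least four half-lines, and an edge joining two junctions shrinks to $x_0$.
\item[(c)] It is not a cone, and a face shrinks to $x_0$.
\end{itemize}
The singular times do not accumulate at $T$, and only finitely many points are of type (b) or (c). As $t\uparrow T$, $\Gamma_t$ converges as a measure to a tame network $\Gamma_T$, smoothly away from those points. At a point of type (b), $\Gamma_T$ has exactly one end along each half-line of $\Sigma$. The faces of $\Gamma_T$ correspond one-to-one to the faces which do not shrink to points.
\end{thm}
\begin{proof}
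\textbf{Step 1: convergence.}
Near $T$ the nonsingular slices lie in some $\mathcal N_\Lambda$. By \eqref{huisken} there are $\sigma_j\to\infty$ along which $\eta\to0$ and $\tilde\Gamma_{\sigma_j}\to\Sigma$, with $F(\Sigma)=\lim F$. Corollary \ref{stable} shows that $\tilde\Gamma_\sigma\to\Sigma$ as $\sigma\to\infty$.

\textbf{Step 2: no topological change in a parabolic region.}
Rescale the flow about $(x_0,T)$ by factors tending to infinity. Since $k\nu=\Phi-x^\perp/2$ and $\int^\infty\eta^2d\sigma<\infty$, we have $\D((y,-1),r)\le C(R)r^2+o(1)$ for $|y|\le R$ and small $r$. By Theorem \ref{noreturn}, $\tilde\Gamma_\sigma$ has no singular point in $B_R$ for large $\sigma$.

Near an interior point of a radial edge of $\Sigma$, also $x^\perp\to0$ in $L^2$, by Lemma \ref{shrinker} applied at almost every time. So the dissipation tends to zero there, and Lemma \ref{flat} applies. Choose $R$ so large that $\Sigma$ is radial outside $B_{R-1}$. Then the topological type of $\tilde\Gamma_\sigma\cap B_R$ is eventually constant. A face contained in $B_R$ shrinks to $x_0$, and by \eqref{area} its rescaled area is at least $\pi/3$.

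\textbf{Step 3: multiplicities.}
A bounded edge of higher multiplicity would give a face in $B_R$ of arbitrarily small area, as at the end of the proof of Proposition \ref{limit}. So bounded edges have multiplicity one. An edge which is a full line has multiplicity one by Lemma \ref{strip}(1).

Suppose that a half-line containing the origin, possibly as its endpoint, has higher multiplicity. By Lemma \ref{disc}(2), two adjacent sheets close up with three corners near its vertex. They keep these corners for all large $\sigma$ by Step 2. The enclosed area $\tilde A(7,\sigma_j)$ tends to zero, contradicting Lemma \ref{strip}(2).

Any remaining edge is a half-line starting at a vertex $p\ne0$ and pointing away from the origin. The other edges at $p$ are bounded or contain the origin, so they have multiplicity one. They leave $p$ at distinct multiples of 60 degrees from the half-line. By balance, its multiplicity is at most $1+\frac12+\frac12=2$.

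The alternatives (a), (b), (c) now follow from Lemma \ref{shrinker}, Lemma \ref{disc}(2) and Step 2.

\textbf{Step 4: no accumulation.}
Suppose that singular points $X_j=(x_j,t_j)$ converge to $(x_0,T)$. We may assume that they are of type (S2), so their Gaussian densities are at least $2$. By Step 2, $r_j=|x_j-x_0|\gg\sqrt{T-t_j}$.

Rescale about $(x_0,T)$ by $1/r_j$. The flows converge to $\sqrt{-t}\,\Sigma$ for $t<0$, and $X_j\to(e,0)$ with $|e|=1$ along a subsequence. By Step 3, the blow-up of $\sqrt{-t}\,\Sigma$ at $(e,0)$ is a line $\Sigma'$ of multiplicity $m\in\{0,1,2\}$. By a diagonal argument, the rescaled flows centered at $X_j$ converge to $\Sigma'$ at suitable starting times. Monotonicity forces $m=2$, and $F\ge F(\Sigma')$ along these flows.

By Corollary \ref{stable}, the cones at $X_j$ converge to the double line $\Sigma'$. This is impossible for the cones in (S2).

\textbf{Step 5: the limit network.}
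The flow is now smooth just before $T$, and has finitely many edges and faces. So there are finitely many points of type (b) or (c). Elsewhere (R2) gives a smooth limit $\Gamma_T$, with finitely many junctions and closed curves. The length ratio bound shows that no mass concentrates at the exceptional points.

Let $x_0$ be such a point, and let $C$ be the asymptotic cone of $\Sigma$, with its multiplicities. By Brakke's inequality, every blow-up of $\H^1\llcorner\Gamma_T$ at $x_0$ is at most $C$. By avoidance of shrinking circles, points $x\in\Gamma_T$ lie within $o(|x-x_0|)$ of $x_0+C$. So near $x_0$, $\Gamma_T\setminus\{x_0\}$ is a $1$-manifold in thin sectors. Each sector contains length at most $2.1r$ in $B_r(x_0)$, for small $r$. Hence each sector contains at most two ends converging to $x_0$, and these make up $\Gamma_T$ in a smaller disc.

Let $\gamma$ be such an end. Put $r=|\gamma(s)-x_0|$ and $r'=\max_{[0,s]}|\gamma-x_0|$. For small $s$, $\gamma$ crosses the annulus between these radii three times. So $3(r'-r)\le2.1r'$, whence $r'\le4r$ and $s\le9r$. Thus $\Gamma_T$ is tame. In case (b), (R3) at every small scale shows that each half-line gives exactly one end.

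Finally, cut out a piece around $x_0$ by one point on each end. By Lemma \ref{avoid}, these points lie in one component of the piece for $t<T$, since all the ends reach $x_0$. This gives the correspondence of faces.
\end{proof}

\section{Continuation from a tame network}\label{Restart}

The metric $g_+=e^{|x|^2/2}dx^2$ is complete and negatively curved. Its geodesics satisfy $k\nu=x^\perp/2$, so a regular geodesic network $\Sigma$ generates the flow $\sqrt t\,\Sigma$. Each geodesic ray is asymptotic to a half-line from the origin. Two rays asymptotic to the same half-line approach each other in $g_+$. By convexity, they cannot leave one point in different directions.

Any $m\ge2$ distinct half-lines are the asymptotes of a regular geodesic tree \cite{MS}. Such a tree is determined by its combinatorial type and its asymptotes \cite[Section 4]{INS}. This follows from the convexity of length when corresponding junctions are joined by geodesics.

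\begin{lem}\label{expander}
Let $C$ consist of $m\ge2$ distinct half-lines, with adjacent sectors labelled differently. There is a regular geodesic forest $\Sigma_C$ with one end asymptotic to each half-line, whose faces inherit these labels.
\end{lem}
\begin{proof}
If all the labels are distinct, take a tree from \cite{MS}. Otherwise two nonadjacent sectors have the same label. They divide the half-lines into two groups of at least two, to which we apply induction on $m$.

The forest of each group lies in the convex half-plane bounded by the geodesic joining the extreme directions of the group. To see this, apply the maximum principle to the distance from that half-plane. The two half-planes are disjoint, because the ends of their boundaries are distinct and not linked. Take the union of the two forests.
\end{proof}

Fix a choice of $\Sigma_C$ for each $C$, compatible with rotations and with renaming of labels. Up to these operations there are finitely many cones of the kind in (S2). Their forests have nonzero curvature, since otherwise they would be regular cones. We define $\e_*>0$ as the minimum, over these cones, of $\int_0^1\int_{\sqrt t\Sigma_C\cap B_1}k^2$.

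\begin{lem}\label{compact}
Let $\Gamma^j_t$ be smooth flows on an open interval, contained in a fixed disc, with bounded length and a bounded number of edges. Suppose that the lengths of the edges and the areas of the faces are bounded below on compact subintervals. Then a subsequence converges smoothly to a flow of regular networks.
\end{lem}
\begin{proof}
Let $\mu_t$ be a limit Brakke flow. By Proposition \ref{limit} it has unit density for almost every $t$. A tangent flow of $\mu$ at a point $X$ is generated by a limit $\Sigma$ as in Lemma \ref{shrinker}, of rescaled networks whose edge lengths and face areas tend to infinity. So $\Sigma$ has no cycle and is a cone. By Lemma \ref{disc}(2), it is a unit-density triod or a line of some multiplicity $m$.

If $m\ge2$, then every tangent flow at $X$ is such a line, since all have the same density. Lemma \ref{flat}, at every small scale, decomposes $\mu$ into $m$ smooth sheets in a backward parabolic region. They are disjoint, by the strong maximum principle and unit density. This contradicts Lemma \ref{strip}(1). So the density is everywhere at most $3/2$, and (R2) applies.
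\end{proof}

\begin{prop}\label{restart}
For every tame network $\Gamma_0$ there is a smooth flow of regular networks $\Gamma_t$, $0<t<\delta$, whose measures and grains converge to those of $\Gamma_0$ as $t\downarrow0$. The convergence is smooth away from the vertices. Topologically, a neighborhood of each vertex is replaced by a forest. At a vertex whose ends have distinct directions, forming a cone $C$, every forward blow-up is $\sqrt t\,\Sigma_C$.
\end{prop}
\begin{proof}
\textbf{Step 1: approximating data.}
We describe the construction at one vertex, placed at the origin. Let $r_j\to0$. Cut each end at its last crossing of $\partial B_{r_j}$, and discard its initial part.

Within thin sectors of $B_{r_j}\setminus B_{r_j/2}$, join each pair of ends having the same direction. If the labels on the two outer sides of the pair agree, use a smooth cap. If they differ, use a junction whose third edge runs inwards. Continue the remaining strands to the origin, along their limiting half-lines in $B_{r_j/2}$. They form a labelled cone $C$, which is empty or has at least two half-lines.

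Replace $C$ by $\sqrt{s_j}\,\Sigma_C$ in $B_{r_j/4}$, interpolate in $B_{r_j/2}\setminus B_{r_j/4}$, and smooth all corners. We obtain regular networks converging to $\Gamma_0$ in measure. Their total curvature near the origin, up to any fixed points on the ends, is bounded independently of $s_j$. So we may choose $s_j\ll r_j^2$ with $s_j\int|k|\le r_j^3$ there. Start the smooth flows $\Gamma^j_t$ from these networks at time $s_j$.

Fix a cut point on each end near the vertex, and one on each closed edge. By (R3), the flows are uniformly smooth near these points for a time independent of $j$. By \eqref{area}, the faces have areas bounded below for such a time. Each tree $\Sigma$ of $\Sigma_C$ gives a piece $K_t$ of $\Gamma^j_t$. This piece is a tree with at most one additional junction on each end of $\Sigma$.

\textbf{Step 2: the pieces almost expand.}
We use the monotone quantity of \cite[Section 3]{INS}. Put $v=2tk-x\cdot\nu$. Under normal motion, $\partial_t(v\,ds)=v_{ss}\,ds$. By \eqref{junc}, $\sum v=0$ at a junction, and
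\[
v_s+\lambda v=2t(k_s+\lambda k)+v_0\cdot Jx
\]
is the same on its three edges. Since $K_t$ is a tree, there is a continuous function $w$ with $w_s=v$ and $w_t=w_{ss}$. We normalize it to vanish in $B_{r_j/4}$ at time $s_j$.

By tameness, a point $x\in K_{s_j}$ outside $B_{r_j/4}$ is joined to that disc by a path of length $O(|x|)$, lying within $o(|x|)$ of a half-line. Take this half-line as the $x_1$-axis and write $x\cdot\nu\,ds=2x_2dx_1-d(x_1x_2)$. We get $|w(x,s_j)|\le\omega(|x|)|x|^2$, where $\omega$ is bounded, independent of $j$, and tends to $0$ at $0$. At the cut points, $w$ and $w_s$ stay uniformly bounded.

Let $s_j\le t_j\to0$, with the flows smooth on $[s_j,t_j)$. Let $\rho_j$ be the backward heat kernel centered at $(0,2t_j)$. In Huisken's formula with weight $w^2$ the junction terms cancel, so
\[
\frac d{dt}\int_{K_t}w^2\rho_j\le-2\int_{K_t}v^2\rho_j+Ce^{-1/(Ct_j)} .
\]
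The initial integral is $o(t_j^2)$. After parabolic rescaling by $t_j^{-1/2}$, we obtain
\begin{equation}\label{almost}
\int_{s_j/t_j}^1\int_{K_t\cap B_R}v^2\to0\qquad\text{for every }R.
\end{equation}
By avoidance of shrinking circles, every limit of the rescaled pieces at times $t\le1$ lies within a distance $d_0=d_0(\Sigma)$ of the asymptotes of $\Sigma$.

\textbf{Step 3: a uniform existence time.}
Choose $R_1$ so large that $\Sigma$ consists of almost radial ends outside $B_{R_1}$, and the $d_0$-neighborhoods of its asymptotes are disjoint there. Let $U$ be the union of $B_{R_1+1}\setminus\overline B_{R_1}$ and a small disc around the midpoint of each bounded edge. Consider the following condition, with a fixed small $C^1$ tolerance.
\begin{itemize}
\item[(H)] In $U$, $t^{-1/2}K_t$ consists of exactly one arc close to each arc of $\Sigma\cap U$, and this arc lies on the corresponding edge of $K_t$.
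\end{itemize}
It holds at $t=s_j$. Let $t_j$ be the supremum of the times up to which the flow is smooth and (H) holds for all pieces. Suppose that $t_j\to0$ along a subsequence, and rescale by $t_j^{-1/2}$.

There are times $t_j'\to1$, $t_j'\le1$, at which $\int_{K_t\cap B_R}v^2\to0$ for every $R$. If $s_j/t_j\to1$, take the initial times; otherwise use \eqref{almost}. At these times the edges subconverge in $C^1_{loc}$ to geodesics of $g_+$. By (H), the junctions coming from $\Sigma$ stay in $B_{R_1}$ and the edges between them do not collapse.

Outside $B_{R_1}$, each limit component stays near one asymptote. An additional junction in the limit would emit two geodesic rays asymptotic to the same half-line, which is impossible. For the same reason no complete geodesic appears there. So the limit has the combinatorial type and the asymptotes of $\Sigma$, and hence equals $\Sigma$.

By (R3) and avoidance, the rescaled pieces converge to $\Sigma$ in $C^1$ near $\overline U$, uniformly for $t_j'\le t<1$. Every edge of $\Gamma^j_t$ contains a cut point or an arc from (H). So no edge or face shrinks to a point at $t_j$. By Theorem \ref{structure} and (R1), the flow continues smoothly past $t_j$, and so does (H). This is a contradiction. Hence $t_j\ge\delta>0$ for large $j$.

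\textbf{Step 4: the limit.}
On compact subsets of $(0,\delta)$ the edge lengths are bounded below, so Lemma \ref{compact} gives a smooth limit flow. By (R3) it converges smoothly to $\Gamma_0$ away from the vertices. Brakke's inequality shows that no mass concentrates at the vertices. The grains converge as well.

If the directions at the vertex are distinct, the pieces $K_t$ make up the whole flow near it. Apply \eqref{almost} and the identification in Step 3 along a diagonal sequence with $s_j/t_j\to0$. This shows that every forward blow-up equals $\sqrt t\,\Sigma_C$ for almost every $t$, and hence for every $t>0$.
\end{proof}

\section{Proof of main theorems}\label{Pr}

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main3}]
Start with Proposition \ref{restart}, and continue smoothly up to the maximal time $T_1$. Theorem \ref{structure} gives a tame network $\Gamma_{T_1}$, to which we apply Proposition \ref{restart} again. We check that the combined flow is piecewise regular.

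Its measures and grains are continuous at $T_1$. No face is created or split, because inserting forests can only merge faces. Near a point of type (a) the flow is smooth across $T_1$. On an edge this follows from the equation. At a junction it follows from (R2), since both the backward and the forward blow-ups are the static triod. A point of type (c) satisfies (S1). A point of type (b) satisfies (S2), by Proposition \ref{restart}, the definition of $\e_*$ and lower semicontinuity of the dissipation.

Repeat this construction. All the times $T_i$ are bounded by the extinction time of a circle enclosing $\Gamma_0$, and by Theorem \ref{structure} they cannot accumulate. So the flow vanishes after finitely many steps. This proves Theorem \ref{main1}. Theorem \ref{main3} is contained in Theorem \ref{structure}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Put $\mu_0=\H^1\llcorner\bigcup_i\partial^*E_{0,i}$. By \cite{BCG}, a partition of finite perimeter in a square is the $L^1$ limit of polygonal partitions whose perimeter measures converge. Apply this in growing squares, giving the exterior the label $1$. We obtain polygonal, hence tame, networks $\Gamma^j_0$. Their grains converge to $E_{0,i}$ in $L^1_{loc}$, their measures converge to $\mu_0$, and $\sup_j\int_{\Gamma_0^j}e^{-a|x|^2}<\infty$ for all $a>0$.

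Let $\Gamma^j_t$ be the flows of Theorem \ref{main1}. By monotonicity, their length ratios are bounded on compact subsets of $\{t>0\}$. Their mass and dissipation are locally bounded up to $t=0$. Since the grains move with normal velocity $k$, they are equicontinuous in $L^1_{loc}$.

A subsequence therefore converges to a Brakke flow $\mu_t$ with continuous grains and $\mu_t\ge\frac12\sum_i\|\nabla\chi_{E_i(t)}\|$. This inequality, lower semicontinuity and Brakke's inequality give $\mu_t\to\mu_0$ as $t\downarrow0$. As $\mu_0\le\H^1\llcorner\Gamma_0$, we may put $V_0=|\Gamma_0|$. Proposition \ref{limit} proves (1).

Suppose that $\H^1(\Gamma_0)<\infty$. By monotonicity, $\spt\mu_t$ is compact for $t>0$. Choose $t_1<t_*$ at which (1) holds. Keep only those edges of $\spt\mu_{t_1}$ which separate different labels, and give them multiplicity one. They form a tame network, from which we continue by Theorem \ref{main1}. At $t_1$ the measure can only decrease and the grains are unchanged. So the result is a Brakke flow satisfying (1) and (2).

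For (3), let $U_1,\dots,U_n$ be the components of $\R^2\setminus\Gamma_0$. On a compact connected smooth subdomain of $U_a$, the length of $\Gamma^j_0$ tends to zero. By the relative isoperimetric inequality and exhaustion, one face of $\Gamma_0^j$ covers $U_a$ up to a set which tends to zero in $L^1_{loc}$. Call these faces principal.

Merge the other faces, one at a time, into an adjacent principal face, and delete all edges which then separate equal labels. This only removes edges, so the convergence of grains and measures is preserved. Now there are at most $n$ faces, with areas bounded below. Faces never split, and by \eqref{area} their areas change at a rate bounded in terms of $n$. So the lower bound persists on an interval $[0,t_2]$ independent of $j$. Choose $t_1<t_2$ above and apply the last part of Proposition \ref{limit}. By balance, a vertex with four edges is a crossing at 60 degrees.
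\end{proof}

\section{Concluding remarks}\label{Final}

\subsection{The initial interval}
For arbitrary rectifiable data we have not proved that one may take $t_*=0$ in Theorem \ref{main2}(2), even for almost all time. An edge of zero length or a face of zero area may persist in the limit flow. It can be removed at any positive time, but flows restarted at times tending to zero might converge back to the degenerate one. For tame data the expanders of Section \ref{Restart} prevent this. For finitely many grains, Theorem \ref{main2}(3) leaves crossings as the only possible defect at almost every time.

\subsection{Double half-lines}
Theorem \ref{main3} gives multiplicity one for all static and all compact tangent flows. It does not settle the multiplicity-one conjecture of \cite{MNPS}. The operator in Lemma \ref{strip}(2) annihilates $y^2-2$, and the comparison argument fails for a gap which starts beyond radius $\sqrt2$. The union of the shrinking lens and its axis is a degenerate shrinker with two double half-lines; compare the examples in \cite{CL}. We do not prove that it occurs as a tangent flow.

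\end{document}
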